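\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\eps{{\varepsilon}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Marcinkiewicz-Zygmund inequalities for arbitrary measures]
{Optimal meshes and Marcinkiewicz-Zygmund inequalities induced by
localized kernels on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Localized kernels reproducing the polynomials of degree $n$ are constructed for an
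arbitrary measure on $\RR^d$ or $\CC^d$.
They are used to prove that for $0<p\le\infty$ the $L^p$-norm of these polynomials
is equivalent to a weighted discrete norm on at most $\lceil(1+\eps)N\rceil$ nodes,
where $N$ is the dimension of the polynomial space.
The constants depend neither on the measure nor on the degree,
and for $p\ge1$ they do not depend on $p$.
In particular, every compact set has optimal polynomial meshes.
Meshes with norming constant close to one and of sharp cardinality are obtained in $\RR^d$,
and near best interpolation at $(1-\eps)N$ nodes is shown to be possible on every compact set.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

The aim of this article is to find out how many point values are needed to control
the norm of a polynomial in several variables when nothing is assumed about the underlying
set or measure.
Let $\Pi_n$ be the space of complex polynomials of total degree $\le n$ on $\CC^d$, $n\ge1$.
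For $0<p<\infty$ we let $\mu\ne0$ be any positive Borel measure on $\CC^d$
(in particular, on $\RR^d$) with $\Pi_n\subset L^p(\mu)$, and we put $K:=\supp\mu$.
For $p=\infty$ we let $K\subset\CC^d$ be any nonempty compact set.
Given a finite set $\cX\subset K$ and weights $w_\xi>0$, write
$$
\|f\|_p:=\Big(\int|f|^pd\mu\Big)^{1/p},
\qquad
\|f\|_{p,\cX}:=\Big(\sum_{\xi\in\cX}w_\xi|f(\xi)|^p\Big)^{1/p},
$$
and $\|f\|_\infty:=\max_K|f|$, $\|f\|_{\infty,\cX}:=\max_\cX|f|$.
We look for Marcinkiewicz-Zygmund inequalities
\begin{equation}\label{MZ}
C^{-1}\|f\|_p\le\|f\|_{p,\cX}\le C\|f\|_p,\qquad f\in\Pi_n.
\end{equation}
They force $\#\cX\ge N_n$, where $N_n$ is the dimension of the space $\Pi_n(K)$ of
restrictions of $\Pi_n$ to $K$.
The problem is whether $O(N_n)$ nodes always suffice with $C$ independent of $n$.
For $p=\infty$ such sets are called {\em optimal meshes}.

We show that the answer is affirmative, and that for any $0<\eps\le1$ one can even have
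\begin{equation}\label{main-count}
\#\cX\le\lceil(1+\eps)N_n\rceil
\quad\mbox{with}\quad
C=C(d,\eps,\min\{p,1\})
\end{equation}
(Theorem~\ref{thm:main}).
The value $\eps=0$ is excluded already for $K=[-1,1]$ and $p=\infty$
by Faber's theorem on Lebesgue constants.

\subsection{The distinction between regular and arbitrary sets}

Inequalities \eqref{MZ} with $O(N_n)$ nodes are well understood when $K$ and $\mu$ are regular.
They hold for doubling weights on an interval \cite{MT},
on the sphere \cite{MNW}, and for doubling weights on the sphere, ball and simplex \cite{Dai}.
For Lebesgue measure on polytopes, $C^2$ domains and some other domains see \cite{DK,DP1}.
On the sphere the count \eqref{main-count} is attained by Fekete points of a slightly
higher degree \cite{MO}.
Necessary density conditions and the local structure of polynomial spaces are studied in \cite{BO,Hu}.

Meshes for the uniform norm were introduced by Calvi and Levenberg \cite{CL}.
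Kro\'o \cite{Kr1} constructed optimal meshes on several classes of domains and conjectured that
they exist on every convex body.
He proved this in the plane \cite{Kr2}, and Dai and Prymak \cite{DP2} proved it in all dimensions.
These arguments rely on a {\bf distance adapted to the set}, in which polynomials obey a Bernstein
inequality and whose balls can be counted.
No such information is at hand on an arbitrary compact set.
The best general bound known to us is $O((n\log n)^d)$, which comes from applying
Fekete points to powers of $f$, see \cite{BBCL}.
Whether the logarithm can be removed has, to our knowledge, remained open.

The theory of general subspaces of $L^p$, surveyed in \cite{KKLT}, does not decide the matter.
For $p=2$ the count \eqref{main-count} is a consequence of the theorem of
Batson, Spielman and Srivastava \cite{BSS}.
For $p<2$ an $N$-dimensional subspace can be discretized with $O(N)$ nodes up to at most
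logarithmic factors \cite{BLM,Ta,SZ}.
For $p>2$ it may require $cN^{p/2}$ nodes, and for $p=\infty$ exponentially many;
with $2N$ nodes the uniform norm is in general controlled only up to a factor of order $\sqrt N$ \cite{KPUU}.
In the case of polynomials one can pass from $p$ to $p/k\le2$ by considering $f^k\in\Pi_{kn}$,
as in \cite{MMMWZ}.
However, this multiplies the number of nodes by about $k^d$.
Even in the absence of logarithms it would therefore give neither \eqref{main-count}, nor a bound uniform in $p$,
nor optimal meshes.

\subsection{A substitute for multivariate cutoff functions}\label{substitute}

Localized kernels and needlets appear in the work of Ivanov, Petrushev and Xu \cite{IPX2} on the cube.
There a smooth cutoff in the total degree fails to produce localized kernels \cite{IPX1}.
The idea of \cite{IPX2} is to cut off in all frequency variables instead, by functions which are
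flat at the coordinate planes and can be assembled from iterated convolutions of characteristic functions.
A positive cubature formula then turns the resulting kernels into building blocks (needlets).

We also combine localized kernels with cubature, but for arbitrary measures.
As there are no frequency variables, we use products of kernels, which on the torus correspond to a multivariate cutoff.
Let $L=n+sm$, $\Delta_k:=\{\alpha\in\NN_0^d:|\alpha|\le k\}$,
and let $G$ and $H$ be the Dirichlet kernels of $\Pi_L$ and $\Pi_m$ on the torus $|x_1|=\dots=|x_d|=1$.
Then
\begin{equation}\label{model}
G(x,y)\Big(\frac{H(y,x)}{H(x,x)}\Big)^s=\sum_{\gamma\in\ZZ^d}\hat A(\gamma)x^\gamma\bar y^\gamma,
\qquad
\hat A={\bf 1}_{\Delta_L}*\underbrace{\chi*\dots*\chi}_{s},
\end{equation}
where $\chi:={\bf 1}_{-\Delta_m}/\#\Delta_m$.
The cutoff $\hat A$ equals $1$ on $\Delta_n$, and for $d>1$ it is not a function of the total degree.
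For $s=1$ this is the classical way of forming de la Vall\'ee Poussin kernels.

The left-hand side of \eqref{model} makes sense on any set and for any two positive definite
polynomial kernels $G$, $H$ of degrees $L$, $m$.
Write their normalizations as $b(x)^*b(y)$ and $a(x)^*a(y)$ with unit vectors $b(x)$, $a(x)$,
and put $\omega(x)^2:=G(x,x)/H(x,x)^s$ (see \S\ref{kernels}).
We shall choose $G$ and $H$ together with a measure $\nu$ on $K$ so that two conditions are met.

\smallskip
\noindent
{\bf First Balancing Condition.}
{\em With a constant $\lambda>0$,
\begin{equation}\label{first}
\int bb^*\,d\nu=I,\qquad \int aa^*\,d\nu\le\lambda I.
\end{equation}}

\noindent
{\bf Second Balancing Condition.}
{\em If $p<\infty$, then $d\nu=\omega^pd\mu$.
If $p=\infty$, then $\omega\le1$ on $K$ and $\omega=1$ on $\supp\nu$.}

\smallskip

The first condition gives localization in an integral form which needs no distance,
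and the second one ties the kernel to the given norm.
The heart of the paper is Theorem~\ref{thm:admissible}: both conditions can be met for every
$\lambda>\#\Delta_L/\#\Delta_m$, which is the value of $\lambda$ on the torus.

For $m=0$ this is the change of density of Lewis \cite{Le}
(see \cite{SZ} for $p<1$ and Kiefer and Wolfowitz \cite{KW} for $p=\infty$).
Balancing a single kernel against a prescribed measure is the subject of Forster's theorem \cite{Fo}
and of Donaldson's balanced metrics \cite{Don}.
The new feature here is that two kernels are balanced against one measure, which itself depends on their quotient.

\subsection{Organization of the paper}

In \S\ref{kernels} we prove a determinant inequality for polynomial kernels on an arbitrary set.
It is used in \S\ref{admissible} to fulfill the balancing conditions.
Cubature formulas are constructed in \S\ref{cubature}, and the localization estimates are given in \S\ref{localized}.
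In \S\ref{MZ-section} we obtain the Marcinkiewicz-Zygmund inequalities and the accompanying needlets.
Section~\ref{applications} contains the applications to meshes and interpolation, and
\S\ref{discussion} some comments on the scope of the results.

\smallskip
\noindent
{\bf Some notation.}
We set $D_k:=\#\Delta_k=\binom{k+d}{d}$ and $N_k:=\dim\Pi_k(K)\le D_k$.
Vectors are columns, $|\cdot|$ is their Euclidean norm, and $^*$ is the conjugate transpose.
For multi-indices $|\alpha|:=\sum_j\alpha_j$.
Inequalities between Hermitian matrices are meant in the sense of quadratic forms.
For compact $K$ we put $E_n(f):=\min_{g\in\Pi_n}\|f-g\|_\infty$.

\section{Polynomial kernels on an arbitrary set}\label{kernels}

\subsection{Standard monomials}

Let $\prec$ be the graded lexicographic order on $\NN_0^d$.
We call $\alpha$ {\em standard} if $x^\alpha$ does not coincide on $K$ with a linear combination of
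monomials $x^{\alpha'}$, $\alpha'\prec\alpha$, and we denote by $\cS_k$ the set of standard elements of $\Delta_k$.
By induction, every monomial $x^\gamma$ coincides on $K$ with a combination of standard monomials
$x^{\alpha}$, $\alpha\preceq\gamma$.
Hence $\{x^\alpha\}_{\alpha\in\cS_k}$ is a basis of $\Pi_k(K)$.
Since $\prec$ is compatible with addition,
\begin{equation}\label{down}
\mbox{if $\gamma$ is standard and $\alpha_j\le\gamma_j$ for all $j$, then $\alpha$ is standard.}
\end{equation}

Let $0\le m\le L$, $\gamma\in\Delta_L$ and $\alpha\in\Delta_m$.
Put $\gamma_0:=L-|\gamma|$, $\alpha_0:=m-|\alpha|$, and
$$
\pi(\gamma,\alpha):=\binom{L}{m}^{-1}\prod_{j=0}^d\binom{\gamma_j}{\alpha_j}.
$$
If an urn holds $\gamma_j$ balls of color $j$, $0\le j\le d$, then $\pi(\gamma,\cdot)$ is the
distribution of the color counts in a random sample of $m$ balls drawn without replacement.
The last assertion of the next lemma is a well known weak form of Macaulay's bound for Hilbert functions.

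\begin{lemma}\label{lem:count}
We have
\begin{equation}\label{sums}
\sum_{\alpha\in\cS_m}\pi(\gamma,\alpha)=1\quad(\gamma\in\cS_L),
\qquad
\sum_{\gamma\in\cS_L}\pi(\gamma,\alpha)\le\frac{D_L}{D_m}\quad(\alpha\in\cS_m).
\end{equation}
Consequently, $N_L\le(D_L/D_m)N_m$.
\end{lemma}

\noindent
{\bf Proof.}
The first relation follows from \eqref{down}.
The sum of $\prod_j\binom{\gamma_j}{\alpha_j}$ over all $\gamma\in\Delta_L$ is the coefficient of $t^L$ in
$$
\prod_{j=0}^d\frac{t^{\alpha_j}}{(1-t)^{\alpha_j+1}}=\frac{t^m}{(1-t)^{m+d+1}},
$$
that is, $\binom{L+d}{m+d}=\binom Lm D_L/D_m$.
This gives the second relation.
Summing $\pi$ over $\cS_L\times\cS_m$ in both orders we get the bound for $N_L$.
$\qed$

\subsection{Kernels induced by positive definite matrices}

From now on $m\ge0$ and $s\ge1$ are integers, and
$$
L:=n+sm,\qquad \kappa:=D_L/D_m.
$$
Let $e_k(x):=(\overline{x^\alpha})_{\alpha\in\cS_k}$.
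To positive definite Hermitian matrices $G$ and $H$ of sizes $N_L$ and $N_m$ we associate the kernels
$$
G(x,y):=e_L(x)^*Ge_L(y),\qquad H(x,y):=e_m(x)^*He_m(y).
$$
They are polynomials in $x$ of degrees $\le L$ and $\le m$, and they are positive on the diagonal because $0$ is standard.
We define unit vectors $a$, $b$ and a weight $\omega=\omega_{G,H}$ by
\begin{equation}\label{def-ab}
a(x):=\frac{H^{1/2}e_m(x)}{H(x,x)^{1/2}},\qquad
b(x):=\frac{G^{1/2}e_L(x)}{G(x,x)^{1/2}},\qquad
\omega(x):=\frac{G(x,x)^{1/2}}{H(x,x)^{s/2}}.
\end{equation}
The monomials $1,x_1^k,\dots,x_d^k$ coincide on $K$ with combinations of the $x^\alpha$, $\alpha\in\cS_k$.
Thus $|e_k(x)|$ is comparable to $(1+|x|)^k$ on $K$, and
\begin{equation}\label{omega-size}
\omega_{G,H}(x)\le c\,\|G\|^{1/2}\|H^{-1}\|^{s/2}(1+|x|)^n,\qquad x\in K,
\end{equation}
with $c$ independent of $G$, $H$, $x$.
In particular, $\omega\in L^p(\mu)$ if $p<\infty$.

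The following inequality is what makes the construction independent of the geometry of $K$.

\begin{lemma}\label{lem:det}
For every $0<H\le I$ there exists $G>0$ such that
$$
\log\det G\ge s\kappa\log\det H
\quad\mbox{and}\quad
\omega_{G,H}(x)^2\le N_L(1+|x|)^{2n},\quad x\in K.
$$
\end{lemma}

\noindent
{\bf Proof.}
Write $H=TT^*$, where $T$ is upper triangular with respect to $\prec$ and has diagonal entries $t_\alpha>0$.
Then $t_\alpha^2\le H_{\alpha\alpha}\le1$ and $\det H=\prod_\alpha t_\alpha^2$.
The entries $h_\alpha(x)$ of the row $e_m(x)^*T$ are polynomials with leading terms $t_\alpha x^\alpha$, and
$H(x,x)=\sum_\alpha|h_\alpha(x)|^2$.

Fix $\gamma\in\cS_L$ and split the $L$ balls of the corresponding urn uniformly at random into $s$ groups of size $m$
and one group of size $n$.
Counting the colors $1,\dots,d$ in each group we obtain
$$
\gamma=\alpha^1+\dots+\alpha^s+\delta,\qquad \alpha^i\in\cS_m,\quad\delta\in\Delta_n,
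$$
where each $\alpha^i$ has distribution $\pi(\gamma,\cdot)$.
We select an outcome with
\begin{equation}\label{outcome}
\sum_{i=1}^s\log t_{\alpha^i}\ge s\sum_{\alpha\in\cS_m}\pi(\gamma,\alpha)\log t_\alpha,
\end{equation}
which is possible since the right-hand side is the mean of the left-hand side.
Put $g_\gamma(x):=x^\delta h_{\alpha^1}(x)\cdots h_{\alpha^s}(x)$.
The leading term of $g_\gamma$ is $t_{\alpha^1}\cdots t_{\alpha^s}x^\gamma$, and on $K$ its remaining terms reduce
to standard monomials preceding $\gamma$.
Hence $(g_\gamma(x))_{\gamma\in\cS_L}=e_L(x)^*\tilde T$ on $K$, where $\tilde T$ is upper triangular and has these leading
coefficients on the diagonal.

Let $G:=\tilde T\tilde T^*$.
By \eqref{outcome}, \eqref{sums} and $\log t_\alpha\le0$,
$$
\log\det G\ge2s\sum_{\alpha\in\cS_m}\log t_\alpha\sum_{\gamma\in\cS_L}\pi(\gamma,\alpha)\ge s\kappa\log\det H.
$$
Finally, $G(x,x)=\sum_\gamma|g_\gamma(x)|^2\le N_L(1+|x|)^{2n}H(x,x)^s$ on $K$.
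$\qed$

\section{Admissible pairs of kernels}\label{admissible}

\begin{definition}
Let $G,H>0$ and let $\nu$ be a finite positive measure on $K$.
The pair $(G,H)$ is called {\bf $\lambda$-admissible} with measure $\nu$ if the functions from \eqref{def-ab}
obey both Balancing Conditions of \S\ref{substitute}.
\end{definition}

\begin{theorem}\label{thm:admissible}
For any $0<p\le\infty$ and $\lambda>\kappa$ there exists a $\lambda$-admissible pair.
\end{theorem}

\noindent
{\bf Proof.}
Assume first that $p<\infty$.
For $G>0$ and $0<H\le I$ set
$$
J(G,H)=J_p(G,H):=\log\det G-\frac2p\int\omega_{G,H}^p\,d\mu.
$$
By \eqref{omega-size} this function is finite and continuous.
We shall maximize it in $G$ and then minimize in $H$, after adding a penalty.
The constants in this proof may depend on all the data; they serve only to secure compactness.

\smallskip
{\em Step 1: Maximization in $G$.}
The function $G\mapsto\int\omega_{G,I}^pd\mu$ is continuous and homogeneous of degree $p/2$ on the cone $G\ge0$.
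It vanishes only at $G=0$, since the standard monomials are independent on $K=\supp\mu$.
As $\omega_{G,H}\ge\omega_{G,I}$, we get
$J(G,H)\le\log\det G-c\|G\|^{p/2}$ with $c>0$.
Therefore, for each $R$,
\begin{equation}\label{compact}
\{G>0: J(G,H)\ge-R\ \mbox{ for some }0<H\le I\}
\end{equation}
lies in a compact set of positive definite matrices.
Thus $\Phi(H):=\max_GJ(G,H)$ is attained.

The maximizer is unique.
Indeed, two maximizers can be written as $G_0$ and $G_1$, where
$G_t=Z\operatorname{diag}(e^{t\tau_j})Z^*$ with $Z$ invertible and $\tau_j\in\RR$.
Then $\log\det G_t$ is affine in $t$, and
$$
G_t(x,x)=\sum_je^{t\tau_j}|z_j(x)|^2,
$$
where $\{z_j\}$ is a basis of $\Pi_L(K)$.
This function is log-convex in $t$, so that $\omega_{G_t,H}(x)^p=e^{\phi_x(t)}$ with $\phi_x$ smooth and convex.
Hence $J(G_t,H)$ is concave, and being maximal at $t=0,1$, it is constant on $[0,1]$.
It follows that $e^{\phi_x}$ is affine on $[0,1]$ for $\mu$-almost all $x$.
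Since $(e^{\phi_x})''=e^{\phi_x}(\phi_x''+(\phi_x')^2)$, for these $x$ the function $G_t(x,x)$ is constant in $t$.
Differentiating twice we find $\sum_j\tau_j^2|z_j(x)|^2=0$ almost everywhere, and so all $\tau_j=0$.

Denote the maximizer by $G[H]$.
If $H_j\to H$, then $\Phi(H_j)\ge J(G[H],H_j)\to\Phi(H)$.
So the matrices $G[H_j]$ stay in a set of the form \eqref{compact}, and each of their limit points maximizes $J(\cdot,H)$.
By uniqueness $G[H]$ and $\Phi(H)$ are continuous in $H$.

\smallskip
{\em Step 2: Minimization in $H$.}
Lemma~\ref{lem:det} gives
\begin{equation}\label{Phi-lower}
\Phi(H)\ge s\kappa\log\det H-c,\qquad 0<H\le I.
\end{equation}
Hence
$$
\Psi(H):=\Phi(H)-s\lambda\log\det H\ge s(\lambda-\kappa)\log\frac1{\det H}-c.
$$
The sets $\{0<H\le I:\det H\ge\eta\}$, $\eta>0$, are compact, so $\Psi$ attains its minimum.
Let $H$ be a minimizer, $G:=G[H]$, and $d\nu:=\omega_{G,H}^pd\mu$.
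The Second Balancing Condition holds by definition.

\smallskip
{\em Step 3: Verification of \eqref{first}.}
For a unit vector $v\in\CC^{N_L}$ replace $G$ by $G^{1/2}(I+tvv^*)G^{1/2}$, $|t|<1$.
This multiplies $\det G$ by $1+t$ and $G(x,x)$ by $1+t|v^*b(x)|^2$.
The derivative of $J$ at $t=0$ vanishes, which means that $\int|v^*b|^2d\nu=1$.
Thus $\int bb^*d\nu=I$, and taking traces, $\nu(K)=N_L$.

For a unit vector $v\in\CC^{N_m}$ and $0<t<1$ put $H_t:=H^{1/2}(I-tvv^*)H^{1/2}$.
Then $0<H_t\le I$, $\det H_t=(1-t)\det H$, and $H_t(x,x)=(1-t|v^*a(x)|^2)H(x,x)$.
Using $\Psi(H_t)\ge\Psi(H)$ and $\Phi(H)\ge J(G[H_t],H)$ we obtain
\begin{align*}
-s\lambda\log(1-t)&\ge J(G[H_t],H)-J(G[H_t],H_t)\\
&=\frac2p\int\Big[(1-t|v^*a|^2)^{-sp/2}-1\Big]\omega_{G[H_t],H}^p\,d\mu\\
&\ge st\int|v^*a|^2\omega_{G[H_t],H}^p\,d\mu.
\end{align*}
We divide by $st$ and let $t\to0$.
Since $G[H_t]\to G$, this yields $\int|v^*a|^2d\nu\le\lambda$, and the case $p<\infty$ is settled.

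\smallskip
{\em Step 4: The case $p=\infty$.}
Take a probability measure $\mu$ with support $K$, and for $2\le q<\infty$ let $\Phi_q$, $\Psi_q$, $G_q$, $H_q$, $\nu_q$
be the objects constructed above for the exponent $q$.
Multiplying the matrix $G$ of Lemma~\ref{lem:det} by a positive constant independent of $H$ we achieve $\omega_{G,H}\le1$ on $K$.
Therefore \eqref{Phi-lower} holds for $\Phi_q$ with $c$ independent of $q$.
Further, $\frac2qy^{q/2}\ge y-1$ for $y\ge0$, and so $J_q\le J_2+1$.
Consequently,
$$
\Psi_q(H_q)\le\Psi_q(I)\le\Phi_2(I)+1,
$$
which bounds $\det H_q$ away from zero.
Then $J_2(G_q,H_q)\ge\Phi_q(H_q)-1$ is bounded below, and all $G_q$ lie in one set \eqref{compact} formed with $J_2$.
Recall also that $\nu_q(K)=N_L$.

Along a sequence $q\to\infty$ we thus have $G_q\to G>0$, $H_q\to H>0$, and $\nu_q\to\nu$ weakly.
The functions \eqref{def-ab} converge uniformly on $K$, so \eqref{first} passes to the limit.
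If $\omega>1$ at a point of $K$, then $\nu_q(K)=\int\omega_{G_q,H_q}^qd\mu\to\infty$, which is false.
For each $\eta>0$ the relatively open set $\{\omega<1-\eta\}$ has $\nu_q$-measure tending to zero, and hence is $\nu$-null.
Thus $\omega\le1$ on $K$ and $\omega=1$ on $\supp\nu$.
$\qed$

\section{Cubature formulas}\label{cubature}

In this section and the next we fix a $\lambda$-admissible pair $(G,H)$ with measure $\nu$.
All that we need from a cubature formula is that it nearly preserve \eqref{first}.

\begin{definition}
Let $\Gamma\ge1$.
A finite positive measure $\sigma$ concentrated on $\supp\nu$ is called a {\bf $\Gamma$-cubature} if
\begin{equation}\label{def-cub}
I\le\int bb^*\,d\sigma\le\Gamma I,\qquad\int aa^*\,d\sigma\le\Gamma\lambda I.
\end{equation}
\end{definition}

Note that $\nu$ itself is a $\Gamma$-cubature for each $\Gamma\ge1$.

\subsection{Exact formulas on real sets}

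Richter's form \cite{Ri} of Tchakaloff's theorem states that for any $k$ real functions integrable with respect to
a positive measure there is a positive combination of at most $k$ point masses on the same space which gives them the same integrals.

\begin{lemma}\label{lem:exact}
If $K\subset\RR^d$, then there is a $1$-cubature supported on at most $2D_{2L}$ points.
\end{lemma}

\noindent
{\bf Proof.}
The entries of $aa^*$ and $bb^*$ are linear combinations of the functions
$x^\alpha/H(x,x)$, $\alpha\in\Delta_{2m}$, and $x^\gamma/G(x,x)$, $\gamma\in\Delta_{2L}$.
These are real and bounded on $K$, and we apply Richter's theorem to them on $\supp\nu$.
$\qed$

\subsection{Formulas with few nodes}

The next lemma is a variant of the main theorem of \cite{BSS} with different families of vectors in the lower and upper bounds,
as in \cite{BDM}.
We repeat the barrier argument of these papers in the form we need.

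\begin{lemma}\label{lem:sparse}
Let $M>N_L$ be an integer and $\theta:=(N_L/M)^{1/2}$.
There is a $\Gamma$-cubature supported on at most $M$ points with
$\Gamma=(1+\theta)(1+2\theta)(1-\theta)^{-2}$.
\end{lemma}

\noindent
{\bf Proof.}
Let $\tilde\nu$ be the product of $\nu$ and the uniform probability on $\{1,-1\}$, and put
$$
z(x,\pm1):=\big(b(x),\pm\lambda^{-1/2}a(x)\big)\in\CC^{N_L+N_m},\qquad x\in\supp\nu.
$$
Then $\int bb^*d\tilde\nu=I$ and $\int zz^*d\tilde\nu\le I$.
Let $\beta:=(1+\theta)/(1-\theta)$.
We claim that if
\begin{equation}\label{barrier}
P>0,\quad Q>0,\quad\tr P^{-1}\le\theta,\quad\tr Q^{-1}\le\theta/\beta,
\end{equation}
then at some point of $\supp\nu\times\{1,-1\}$ and for some $t>0$ the matrices
$P-I+tbb^*$ and $Q+\beta I-tzz^*$ satisfy \eqref{barrier} as well.

Set $P_1:=P-I>0$, $Q_1:=Q+\beta I$, and
\begin{align*}
\rho&:=\tr P_1^{-1}-\tr P^{-1}=\tr(P_1^{-1}P^{-1}),\\
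\rho'&:=\tr Q^{-1}-\tr Q_1^{-1}=\beta\tr(Q^{-1}Q_1^{-1})\ge\beta\tr Q_1^{-2}.
\end{align*}
Consider the functions
$$
F_1:=\frac{b^*P_1^{-2}b}{\rho}-b^*P_1^{-1}b,\qquad
F_2:=\frac{z^*Q_1^{-2}z}{\rho'}+z^*Q_1^{-1}z>0.
$$
By the Cauchy-Schwarz inequality,
$\rho^2\le\tr(P_1^{-2}P^{-1})\tr P^{-1}\le\tr(P_1^{-2}P^{-1})$, and the last trace equals $\tr P_1^{-2}-\rho$.
Hence
$$
\int F_1\,d\tilde\nu\ge1+\rho-\tr P_1^{-1}\ge1-\theta=\frac{1+\theta}{\beta}\ge\int F_2\,d\tilde\nu.
$$
Choose a point where $F_1\ge F_2$ and put $t:=1/F_2$.
Then $tz^*Q_1^{-1}z<1$, so that $Q_1-tzz^*>0$, and the Sherman-Morrison formula gives
\begin{align*}
\tr(P_1+tbb^*)^{-1}&=\tr P_1^{-1}-\frac{b^*P_1^{-2}b}{t^{-1}+b^*P_1^{-1}b}\le\tr P_1^{-1}-\rho=\tr P^{-1},\\
\tr(Q_1-tzz^*)^{-1}&=\tr Q_1^{-1}+\frac{z^*Q_1^{-2}z}{t^{-1}-z^*Q_1^{-1}z}=\tr Q_1^{-1}+\rho'=\tr Q^{-1}.
\end{align*}
This proves the claim.

The matrices $P=\theta MI$ and $Q=2\theta M\beta I$ satisfy \eqref{barrier}, because $N_m\le N_L=\theta^2M$.
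Applying the claim $M$ times we get points $x_i\in\supp\nu$, vectors $b_i$, $z_i$ and numbers $t_i>0$ with
$$
\sum_it_ib_ib_i^*\ge(1-\theta)MI,\qquad\sum_it_iz_iz_i^*\le(1+2\theta)M\beta I.
$$
The diagonal blocks of the second inequality show that the measure
$\sigma:=\frac1{(1-\theta)M}\sum_it_i\delta_{x_i}$ obeys \eqref{def-cub}.
$\qed$

\section{Localized kernels}\label{localized}

For a $\Gamma$-cubature $\sigma$ put $S_\sigma:=\int bb^*d\sigma$ and define
\begin{equation}\label{def-Lambda}
\Lambda_\sigma(x,y):=\big(b(x)^*S_\sigma^{-1}b(y)\big)\big(a(y)^*a(x)\big)^s,\qquad x,y\in K.
\end{equation}
For $\sigma=\nu$ this is a normalized form of the kernel \eqref{model}.

We shall use the following observation twice.
For any $f\in\Pi_n$ and $x\in K$ there is $v\in\CC^{N_L}$ such that
\begin{equation}\label{product}
\frac{f(y)}{\omega(y)}\big(a(y)^*a(x)\big)^s=b(y)^*v,\qquad y\in K.
\end{equation}
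Indeed, the left-hand side equals $g(y)G(y,y)^{-1/2}$, where
$$
g(y):=f(y)H(y,x)^sH(x,x)^{-s/2}
$$
belongs to $\Pi_L$, and every element of $\Pi_L(K)$ has the form $e_L(y)^*G^{1/2}v$.

\begin{theorem}\label{thm:kernel}
Let $\sigma$ and $\tau$ be $\Gamma$-cubatures. Then
\begin{equation}\label{reproduce}
\frac{f(x)}{\omega(x)}=\int\Lambda_\sigma(x,y)\frac{f(y)}{\omega(y)}\,d\sigma(y),
\qquad f\in\Pi_n,\quad x\in K,
\end{equation}
and
\begin{equation}\label{Schur}
\sup_{x\in K}\int|\Lambda_\sigma(x,y)|\,d\sigma(y)\le\Gamma\sqrt\lambda,\qquad
\sup_{y\in K}\int|\Lambda_\sigma(x,y)|\,d\tau(x)\le\Gamma\sqrt\lambda.
\end{equation}
Consequently, for $1\le q\le\infty$ the operator
$T_\sigma u:=\int\Lambda_\sigma(\cdot,y)u(y)d\sigma(y)$
maps $L^q(\sigma)$ into $L^q(\tau)$ with norm at most $\Gamma\sqrt\lambda$.
\end{theorem}

\noindent
{\bf Proof.}
By \eqref{product} the integral in \eqref{reproduce} equals $b(x)^*S_\sigma^{-1}S_\sigma v=b(x)^*v$.
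This is $f(x)/\omega(x)$, by \eqref{product} with $y=x$.

Next, $|a(y)^*a(x)|\le1$ and $|S_\sigma^{-1}b(y)|\le1$.
Hence \eqref{def-cub} gives
$$
\Big(\int|\Lambda_\sigma(x,y)|d\tau(x)\Big)^2
\le\int|b(x)^*S_\sigma^{-1}b(y)|^2d\tau(x)\int|a(y)^*a(x)|^2d\tau(x)\le\Gamma\cdot\Gamma\lambda.
$$
This is the second estimate in \eqref{Schur}.
The first one is its special case $\tau=\sigma$, because $|\Lambda_\sigma|$ is symmetric.
The last assertion is Schur's test.
$\qed$

\smallskip

For small exponents we need a larger $s$, that is, a smoother cutoff in \eqref{model}.

\begin{lemma}\label{lem:small-p}
Let $0<q\le2$ and $sq\ge2$.
Then for any $\Gamma$-cubatures $\sigma$, $\tau$ and any $f\in\Pi_n$
$$
\int|f/\omega|^q\,d\tau\le\Gamma\lambda\int|f/\omega|^q\,d\sigma.
$$
\end{lemma}

\noindent
{\bf Proof.}
Fix $x\in K$, let $h(y):=|b(y)^*v|$ with $v$ from \eqref{product}, and let $A:=\sup_Kh$.
Then
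$$
A^2\le|v|^2\le\int h^2d\sigma\le A^{2-q}\int h^qd\sigma,
$$
and so $h(x)^q\le A^q\le\int h^qd\sigma$.
Since $sq\ge2$, this implies
$$
\Big|\frac{f(x)}{\omega(x)}\Big|^q\le\int\Big|\frac{f(y)}{\omega(y)}\Big|^q|a(y)^*a(x)|^2\,d\sigma(y).
$$
It remains to integrate with respect to $d\tau(x)$ and use \eqref{def-cub}.
$\qed$

\section{Marcinkiewicz-Zygmund inequalities and building blocks}\label{MZ-section}

\subsection{Nodes, weights and needlets}

Let $(G,H)$ be $\lambda$-admissible and let
$\sigma=\sum_{\xi\in\cX}\sigma_\xi\delta_\xi$, $\sigma_\xi>0$, be a finitely supported $\Gamma$-cubature.
We define the weights (for $p<\infty$) and the {\em needlets} by
$$
w_\xi:=\sigma_\xi\,\omega(\xi)^{-p},\qquad
\psi_\xi(x):=\sigma_\xi\frac{\omega(x)}{\omega(\xi)}\Lambda_\sigma(x,\xi),\qquad\xi\in\cX.
$$
By \eqref{def-ab} and \eqref{def-Lambda} the $\psi_\xi$ are rational functions of $x$ and $\bar x$ with the common
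positive denominator $H(x,x)$.

\begin{proposition}\label{prop:MZ}
$(i)$ If $1\le p\le\infty$, then \eqref{MZ} holds with $C=\Gamma\sqrt\lambda$.
Moreover, for all $f\in\Pi_n$ and $h:\cX\to\CC$,
\begin{equation}\label{needlets}
f=\sum_{\xi\in\cX}f(\xi)\psi_\xi\quad\mbox{on }K,
\qquad
\Big\|\sum_{\xi\in\cX}h(\xi)\psi_\xi\Big\|_p\le C\|h\|_{p,\cX}.
\end{equation}

$(ii)$ If $0<p<1$ and $sp\ge2$, then \eqref{MZ} holds with $C=(\Gamma\lambda)^{1/p}$.
\end{proposition}

\noindent
{\bf Proof.}
For $p<\infty$ the Second Balancing Condition and the choice of the weights give
\begin{equation}\label{norms}
\|f\|_p=\|f/\omega\|_{L^p(\nu)},\qquad\|f\|_{p,\cX}=\|f/\omega\|_{L^p(\sigma)}
\end{equation}
for any measurable $f$.
Part (ii) now follows from Lemma~\ref{lem:small-p} applied to $\sigma$ and $\nu$ in both orders.

In part (i) the expansion of $f$ is \eqref{reproduce}.
Let $1\le p<\infty$.
As $\sum_\xi h(\xi)\psi_\xi=\omega T_\sigma(h/\omega)$, the estimate in \eqref{needlets} follows from \eqref{norms}
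and the bound for $T_\sigma:L^p(\sigma)\to L^p(\nu)$.
The choice $h=f|_\cX$ gives the left inequality in \eqref{MZ}.
The right one follows from $f/\omega=T_\nu(f/\omega)$ and the bound for $T_\nu:L^p(\nu)\to L^p(\sigma)$.

If $p=\infty$, then $\omega(x)\le1=\omega(\xi)$ for $x\in K$, $\xi\in\cX$, and \eqref{Schur} yields
$\sum_\xi|\psi_\xi(x)|\le\Gamma\sqrt\lambda$ on $K$.
This gives \eqref{needlets} and the left inequality in \eqref{MZ}.
In particular $C\ge1$, and the right inequality is trivial.
$\qed$

\subsection{Inequalities with a nearly minimal number of nodes}

We are ready for the main result.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $0<\eps\le1$.
Suppose that either $0<p<\infty$ and $\mu\ne0$ is a positive Borel measure on $\CC^d$ with support $K$ and $\Pi_n\subset L^p(\mu)$,
or $p=\infty$ and $K\subset\CC^d$ is a nonempty compact set.
Then there exist $\cX\subset K$ and positive weights such that
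$$
\#\cX\le\lceil(1+\eps)N_n\rceil
$$
and \eqref{MZ} holds with a constant $C$ depending only on $d$, $\eps$ and $p$.
For $1\le p\le\infty$ one can take
$$
C=384\,\eps^{-2}(5d/\eps)^{d/2},
$$
and there are continuous functions $\psi_\xi$ satisfying \eqref{needlets} with this constant.
\end{theorem}

\noindent
{\bf Proof.}
Let $s:=1$ if $p\ge1$ and $s:=\lceil2/p\rceil$ if $p<1$.
Put $m:=\lfloor\eps n/(4ds)\rfloor$.
Then $n/(m+1)<4ds/\eps$, and therefore
$$
\kappa=\prod_{j=1}^d\frac{L+j}{m+j}\le\Big(s+\frac n{m+1}\Big)^d<\Big(\frac{5ds}\eps\Big)^d=:\lambda.
$$
Theorem~\ref{thm:admissible} provides a $\lambda$-admissible pair.
By Lemma~\ref{lem:count} with $n$ in place of $m$,
$$
N_L\le(L/n)^dN_n\le e^{\eps/4}N_n\le(1+\eps/2)N_n.
$$
We apply Lemma~\ref{lem:sparse} with $M:=\lceil(1+\eps)N_n\rceil$.
Here $\theta^2\le1-\eps/4$, so that $1-\theta\ge\eps/8$ and $\Gamma\le384\,\eps^{-2}$.
Proposition~\ref{prop:MZ} completes the proof.
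$\qed$

\subsection{Inequalities with constants close to one}

Taking $m$ large rather than small we obtain a bound in which the constant is absolute.

\begin{theorem}\label{thm:isometric}
In the setting of Theorem~\ref{thm:main} let $K\subset\RR^d$ and $1\le p\le\infty$.
Then \eqref{MZ} and \eqref{needlets} hold with $C=1+\eps$ for a set $\cX\subset K$ with
$\#\cX\le(40n/\eps)^d$.
\end{theorem}

\noindent
{\bf Proof.}
Let $s:=1$ and $m:=\lceil dn/\eps\rceil$.
Then $\kappa\le(1+n/m)^d\le e^\eps<(1+\eps)^2=:\lambda$.
We combine Theorem~\ref{thm:admissible}, Lemma~\ref{lem:exact} and Proposition~\ref{prop:MZ}.
Since $2L+d\le7dn/\eps$, the number of nodes is at most
$$
2D_{2L}\le2\Big(\frac{e(2L+d)}d\Big)^d\le\Big(\frac{40n}\eps\Big)^d. \qed
$$

\section{Application to optimal meshes and interpolation}\label{applications}

Throughout this section $K$ is compact and $p=\infty$.

\subsection{Optimal meshes}

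\begin{corollary}\label{cor:mesh}
Every compact set $K\subset\CC^d$ has optimal meshes.
More precisely, for each $n\ge1$ there are a set $\cX\subset K$ with $\#\cX\le2N_n$ and functions $\psi_\xi\in C(K)$ such that
$\|g\|_\infty\le c(d)\max_\cX|g|$ for $g\in\Pi_n$ and
$$
\Big\|f-\sum_{\xi\in\cX}f(\xi)\psi_\xi\Big\|_\infty\le(1+c(d))E_n(f),\qquad f\in C(K).
$$
\end{corollary}

\noindent
{\bf Proof.}
Use Theorem~\ref{thm:main} with $\eps=1$, and apply \eqref{needlets} to a best approximation $g$ of $f$ and to $h=(f-g)|_\cX$.
$\qed$

\smallskip

On real sets the worst-case size of a mesh can be found in terms of all three parameters $n$, $d$, $\eps$.
The use of Chebyshev polynomials below is borrowed from Barvinok's work \cite{Bar} on linear functions.

\begin{theorem}\label{thm:sharp}
Let $0<\eps\le1$.
Every compact set $K\subset\RR^d$ contains a set $\cX$ with $\#\cX\le(80n/\sqrt\eps)^d$ such that
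\begin{equation}\label{norming}
\|f\|_\infty\le(1+\eps)\max_\cX|f|,\qquad f\in\Pi_n.
\end{equation}
If $K$ is the Euclidean unit ball and $n\ge2$, then every $\cX\subset K$ obeying \eqref{norming} has at least
$(n/(9\sqrt\eps))^d$ points.
\end{theorem}

\noindent
{\bf Proof.}
Let $k:=\lceil\eps^{-1/2}\rceil\le2\eps^{-1/2}$.
By Theorem~\ref{thm:isometric} there is $\cX\subset K$ with $\#\cX\le(40kn)^d$ and
$\|g\|_\infty\le2\max_\cX|g|$ for $g\in\Pi_{kn}$.
Suppose that $f\in\Pi_n$ is real and $|f|\le1$ on $\cX$.
Then $|T_k\circ f|\le2$ on $K$, where $T_k$ is the Chebyshev polynomial.
As $T_k$ increases on $[1,\infty)$ and $T_k(1+\eps)\ge1+k^2\eps\ge2$, we get $\|f\|_\infty\le1+\eps$.
For complex $f$ apply this to the real parts of $e^{it}f$, $t\in\RR$.

For the lower bound let $k\ge3$ be the odd number in $\{n,n+1\}$.
Define an even polynomial $R$ of degree $k-1\le n$ by
$$
R(\sin t):=\frac{\sin kt}{k\sin t}=\frac1k\sum_{|j|\le(k-1)/2}\cos2jt.
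$$
If $\pi/k\le t\le\pi/2$, then $|R(\sin t)|\le(k\sin(\pi/k))^{-1}<1/2$.
If $0\le t\le\pi/k$, then the inequality $\cos y\le1-2y^2/\pi^2$, $|y|\le\pi$, gives
$$
0\le R(\sin t)\le1-\frac{2(k^2-1)}{3\pi^2}t^2\le1-\frac{n^2\sin^2t}{17}.
$$
Hence $0\le u\le1$ and $|R(u)|\ge(1+\eps)^{-1}$ imply $u\le\sqrt{17\eps}/n$.
Now apply \eqref{norming} to $f(x):=R(|x-x_0|/2)$ with $x_0\in K$.
Since $f(x_0)=1$, some node lies within distance $2\sqrt{17\eps}/n\le9\sqrt\eps/n$ of $x_0$.
The balls of this radius about the nodes therefore cover $K$, and we compare volumes.
$\qed$

\subsection{Interpolation at a nearly maximal number of nodes}

Erd\H{o}s \cite{Er} showed that on an interval interpolation at suitable nodes can be made convergent
if the degree is allowed to exceed the number of nodes by a fixed proportion.
Theorem~\ref{thm:main} yields such nodes on every compact set.
We need a standard argument from the local theory of Banach spaces, cf.\ \cite{El}.
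It rests on the Sauer-Shelah lemma \cite{Sa}:
if a set $\mathcal A\subset\{-1,1\}^M$ has more than $\sum_{j\le r}\binom Mj$ elements,
then on some set of more than $r$ coordinates its elements realize all sign patterns.

\begin{lemma}\label{lem:shatter}
Let $E\subset\RR^M$ be a subspace of codimension at most $k$, where $0<13k\le M$.
Then there is a set $S$ of more than $M/4$ coordinates such that every $y\in[-1,1]^S$ is the restriction of
a vector $v\in E$ with $\|v\|_{\ell^\infty}\le3$.
\end{lemma}

\noindent
{\bf Proof.}
The unit ball of the quotient $\ell^\infty_M/E$ can be covered by at most $5^k$ balls of radius $1/2$.
One of them contains the images of a set $\mathcal A$ of sign vectors with
$$
\#\mathcal A\ge2^M5^{-k}>2^Me^{-M/8}\ge\sum_{j\le M/4}\binom Mj,
$$
where the last step is Hoeffding's inequality.
Let $S$ be given by the Sauer-Shelah lemma.
For $y\in\{-1,1\}^S$ pick $u,u'\in\mathcal A$ with restrictions $y$ and $-y$.
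The vector $(u-u')/2$ is within $1/2$ of $E$.
So there is $v\in E$ with $\|v\|_{\ell^\infty}\le3/2$ and $\|v|_S-y\|_{\ell^\infty}\le1/2$.
By convexity the same is true for all $y\in[-1,1]^S$.
We repeat this for the successive errors and sum a geometric series.
$\qed$

\begin{theorem}\label{thm:interpolation}
For every compact set $K\subset\CC^d$, $n\ge1$ and $0<\eps<1$ there is a set $\cY\subset K$ with
$\#\cY\ge(1-\eps)N_n$ which has the following property.
For each $f\in C(K)$ there exists $g\in\Pi_n$ such that
$$
g=f\quad\mbox{on }\cY\qquad\mbox{and}\qquad\|f-g\|_\infty\le c(d,\eps)E_n(f).
$$
\end{theorem}

\noindent
{\bf Proof.}
After subtracting a best approximation of $f$, it suffices to interpolate any data of modulus $\le1$ on $\cY$ by
a polynomial $g\in\Pi_n$ with $\|g\|_\infty\le c(d,\eps)$.
Let $N:=N_n$ and $\delta:=\eps/52$.
If $N<1/\delta$, we take for $\cY$ a set of $N$ Fekete points of $\Pi_n(K)$.
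Their Lagrange polynomials are bounded by $1$ on $K$, and so $\|g\|_\infty\le1/\delta$.

Let $N\ge1/\delta$ and let $\cX$ be given by Theorem~\ref{thm:main} with $\delta$ in place of $\eps$.
Then $N\le\#\cX\le(1+2\delta)N$.
We view $E:=\Pi_n|_\cX$ as a real subspace of $\RR^{I_0}$, where $I_0$ consists of two coordinates for each node.
Thus $\#I_0\le3N$, and the codimension of $E$ is at most $k:=4\delta N$.

Suppose $I_j\subset I_0$ has been defined and $\#I_j\ge13k=\eps N$.
The vectors in $E$ which vanish outside $I_j$ form a subspace $E_j\subset\RR^{I_j}$ of codimension at most $k$.
Let $S_j\subset I_j$ be the set given by Lemma~\ref{lem:shatter} for $E_j$, and put $I_{j+1}:=I_j\setminus S_j$.
As $\#I_{j+1}\le\frac34\#I_j$, we reach $\#I_r<\eps N$ for some $r\le c(\eps)$.

Real data bounded by $1$ on $S_0\cup\dots\cup S_{r-1}$ can now be matched successively on $S_0,S_1,\dots$ by adding vectors
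from $E_0,E_1,\dots$, since the elements of $E_j$ vanish on $S_0\cup\dots\cup S_{j-1}$.
By induction the sum of the first $j$ vectors is bounded by $4^j-1$.
Let $\cY$ consist of the nodes neither of whose coordinates lies in $I_r$.
Then $\#\cY\ge(1-\eps)N$, and data of modulus $\le1$ on $\cY$ are interpolated by some $g\in\Pi_n$ with
$\max_\cX|g|\le\sqrt2\cdot4^r$.
By \eqref{MZ}, $\|g\|_\infty\le c(d,\eps)$.
$\qed$

\section{Discussion}\label{discussion}

Since $N_n$ is the dimension of the restricted space, Theorem~\ref{thm:main} applies without loss to subsets of
spheres, tori and other algebraic varieties, and the constant does not depend on the degree or the singularities of the variety.
The measure may have unbounded support and may vary with $n$, so that exponential and varying weights are included.
For $p\ge1$ the proof of \eqref{MZ} uses only the linear identity \eqref{reproduce} and the bounds \eqref{Schur} for $|\Lambda_\sigma|$.
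The same nodes, weights and constants therefore serve for polynomials with coefficients in any complex Banach space.

Some features of the theory on the cube are lost in this generality.
One choice of nodes and weights cannot serve all $p$ with a common constant.
For the Gaussian measure on $\RR$ and $f(x)=x$ we have $\|f\|_p\to\infty$ as $p\to\infty$,
while $\|f\|_{p,\cX}$ stays bounded for fixed nodes and weights.
Our kernels are localized in the sense of \eqref{Schur}, which is weaker than the pointwise decay established in \cite{IPX2}.
Also, the needlets $\psi_\xi$ are rational functions.
We do not know whether they can always be replaced by polynomials of degree $O(n)$.

Finally, the dependence on $\eps$ is shown to be sharp only in Theorem~\ref{thm:sharp}.
We have not determined the best constant in Theorem~\ref{thm:main} as $\eps\to0$,
nor the best number of nodes in Theorem~\ref{thm:isometric} for $p<\infty$.

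\end{document}
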